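\documentclass[11pt,fleqn]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[boxed]{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\providecommand{\eqdef}{:=}

\title{Metric Decompositions of Fat-Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fat minors are the large-scale analogue of graph minors: the parts of a model must be far apart, rather than merely disjoint. Graphs that exclude an ordinary minor admit padded decompositions with a constant parameter, and have bounded asymptotic dimension. Bonamy, Bousquet, Esperet, Groenland, Liu, Pirot and Scott asked whether excluding a fat minor also bounds the asymptotic dimension.

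We answer this question affirmatively. Every graph with no $\delta$-fat $K_h$ minor has Assouad--Nagata dimension, and hence asymptotic dimension, at most $3^h-1$. If the graph is finite, it also admits an $O(h)$-padded decomposition at every scale $\Delta\ge 200h\delta$. No assumption is made on degrees or on induced subgraphs.

The construction carves balls in subgraphs, so that each vertex is threatened by only two balls per round. The centers of these balls are sets that need not be connected, but can be reconnected far from any few prescribed vertices.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many arguments about a metric space begin by cutting it into pieces of bounded diameter while keeping most small balls intact. The randomized form of this step underlies approximation algorithms for cut problems \cite{KPR93} and metric embeddings \cite{Bartal96,KLMN05}. Its deterministic form is Gromov's asymptotic dimension \cite{Gromov93}, a basic invariant of geometric group theory. We recall both notions.

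Throughout, $G=(V,E)$ is a connected unweighted graph with shortest-path metric $d_G$, and $B_G(x,s)$ is the closed ball of radius $s$ around $x$. Diameters are always measured in $d_G$. For a partition $\Pi$ of $V$, we write $\Pi(x)$ for the part, or \emph{cluster}, that contains $x$. The first definition follows \cite{AGGNT14,KK17}, up to the constant that bounds $\gamma$.

\begin{definition}\label{def:beta}
A finite graph $G$ is \emph{$\beta$-decomposable at scale $\Delta$} if there is a random partition $\Pi$ of $V$ with the following properties.
\begin{enumerate}
\item[(a)] Diameter: every cluster of $\Pi$ has diameter at most $\Delta$.
\item[(b)] Padding: $\Pr[B_G(x,\gamma\Delta)\subseteq\Pi(x)]\ge 2^{-\beta\gamma}$ for all $x\in V$ and $0\le\gamma\le 1/2000$.
\end{enumerate}
\end{definition}

A family of sets is \emph{$s$-separated} if its distinct members are at distance greater than $s$.

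\begin{definition}\label{def:dim}
A class of graphs has \emph{asymptotic dimension} at most $d$ if there is a function $g$ such that for every $s>0$, the vertices of every graph in the class are covered by $d+1$ families, each $s$-separated and consisting of sets of diameter at most $g(s)$. If one can take $g(s)=cs$ for a constant $c$, the class has \emph{Assouad--Nagata dimension} at most $d$.
\end{definition}

General $n$-vertex graphs have $\beta=O(\log n)$, which is tight \cite{Bartal96}, and their asymptotic dimension is infinite. Excluding a minor changes both facts. For $K_h$-minor-free graphs, Klein, Plotkin and Rao \cite{KPR93} obtained a padding parameter that depends only on $h$. It was improved to $O(h^2)$ \cite{FT03}, to $O(h)$ \cite{AGGNT14}, and finally to $O(\log h)$ \cite{CF25}. The method of \cite{KPR93} also bounds the dimension by an exponential function of $h$ \cite{OR15}, and the optimal bound is now known to be $2$ \cite{BBE24,Distel23,Liu25}.

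These conclusions concern only large-scale geometry. The hypothesis does not: attaching a clique to one v	ertex creates a large minor and barely changes the metric. In this paper we work with the corresponding large-scale hypothesis.

\paragraph{Fat Minors.}
The following notion is central to coarse graph theory; see \cite{BBE24,GP25}.

\begin{definition}\label{def:fat}
Let $\delta\ge1$. A \emph{$\delta$-fat $K_h$ minor} of $G$ consists of connected vertex sets $B_1,\dots,B_h$ and, for every pair $e=\{i,j\}\subseteq[h]$, a path $P_e$ from $B_i$ to $B_j$ whose interior avoids $B_i\cup B_j$. Every two of these objects must be at distance at least $\delta$ in $G$, except for $P_e$ and $B_i$ when $i\in e$.
\end{definition}

A $\delta$-fat $K_h$ minor contains a $\delta$-fat minor of every $h$-vertex graph, so it suffices to exclude cliques. Bonamy et al.\ \cite{BBE24} asked whether excluding a fat minor bounds the asymptotic dimension. One cannot simply reduce the question to ordinary minors, because fat-minor-free graphs need not be quasi-isometric to minor-free ones \cite{DHIM24,AD25}.

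The answer is known to be positive in special cases. Hickingbotham \cite{Hick25} proved the bound $2$ for hereditary classes of bounded degree. String graphs are quasi-isometric to planar graphs \cite{Davies25,CCTZ25}. Lee \cite{Lee17} extended the method of \cite{KPR93}, with parameter $O(h^2)$, to region intersection graphs. He worked with an induced variant of clique minors, which is close to the case $\delta=2$. Recent work also gives coarse separator theorems for fat-minor-free \cite{BLPP26} and induced-minor-free \cite{FKLL26} graphs. For general $\delta$, we know of no earlier bound on the dimension, nor of a padding parameter below $O(\log n)$.

\subsection{Main Results}

In all statements, $h\ge2$ is an integer and $\delta\ge1$.

\begin{theorem}\label{th:dec}
Every finite graph with no $\delta$-fat $K_h$ minor is $2000h$-decomposable at every scale $\Delta\ge200h\delta$.
\end{theorem}

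For fixed $h$, the partition can be sampled in polynomial time. The same construction, with its random choices replaced by a short list of fixed ones, answers the question of \cite{BBE24}.

\begin{theorem}\label{th:dim}
The class of graphs, finite or infinite, with no $\delta$-fat $K_h$ minor has Assouad--Nagata dimension at most $3^h-1$, with $c=500h^3\delta$. In particular, its asymptotic dimension is at most $3^h-1$.
\end{theorem}

Hence a Cayley graph of infinite asymptotic dimension contains every finite graph as a $\delta$-fat minor, for every $\delta$. The case $\delta=2$ covers induced minors.

\begin{corollary}
If $G$ excludes an $h$-vertex graph $H$ as an induced minor, then the conclusions of Theorems~\ref{th:dec} and~\ref{th:dim} hold with $\delta=2$.
\end{corollary}

Indeed, let $V(H)=[h]$ and suppose that $G$ has a $2$-fat $K_h$ minor. For every edge $\{i,j\}$ of $H$ with $i<j$, add the interior of $P_{\{i,j\}}$ to $B_i$. The resulting sets model $H$ as an induced minor.

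Theorem~\ref{th:dec} can also be plugged into known embedding results. Suppose that at every scale $\Delta$, an $n$-point metric has a random partition into clusters of diameter at most $\Delta$ that leaves each ball of radius $\Delta/\alpha$ intact with probability at least $1/2$. Then it embeds in Hilbert space with distortion $O(\sqrt{\alpha\log n})$ \cite{KLMN05}. We may take $\alpha=2000h\delta$, using singletons at scales below $200h\delta$. Thus $n$-vertex graphs with no $\delta$-fat $K_h$ minor embed with distortion $O(\sqrt{h\delta\log n})$.

We do not expect the dependence on $h$ to be optimal. Our proof leaves open whether dimension $2$ and padding parameter $O(\log h)$ hold for fat minors as well.

\subsection{Techniques}

\paragraph{Repeated Chopping.}
As in \cite{KPR93,FT03,Lee17}, we cut the graph into annuli, repeat this inside every piece for $h$ rounds, and extract a minor from any piece that remains large. In the classical argument, a branch set is made of shortest paths in the current piece. Such a path may run along the boundary of the piece, right next to a path used for an earlier round. The two are disjoint but not far apart. Thickening the piece merely moves the boundary.

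\paragraph{Carving Balls in Subgraphs.}
Our starting point is the idea of Kamma and Krauthgamer \cite{KK17}, itself inspired by \cite{AGGNT14}, of giving each center its own subgraph. The subgraph limits the number of centers that \emph{threaten} a vertex, meaning that their balls might cut its neighborhood. It does so both by lengthening distances and by omitting vertices altogether. We use both effects. Distances are measured in a \emph{domain} that stays away from the centers of earlier rounds, and each ball is confined to a set chosen so that only two centers matter for any vertex. Our last step is the truncated-exponential carving of \cite{Bartal96,KK17}.

\paragraph{Centers That Can Be Reconnected.}
The new ingredient is the choice of centers. Call a set small if $\binom h2$ balls of a suitable radius cover it. Our centers are growing subsets of the current piece. A center may jump to a nearby connected set, but only if that set is not small. The path realizing the jump is not specified in advance. The minor is built around $\binom h2$ vertices, and once these are known, every jump can be realized far from all of them. A nearby set that is too small to offer this freedom is already an acceptable piece, and we cut it off.

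\subsection{Preliminaries}

A vertex set is \emph{connected} if it induces a connected subgraph, and its \emph{components} are those of the induced subgraph. For a subgraph $F$ and a set $I\subseteq V(F)$, let $B_F(I,s)\eqdef\{v\in V(F):d_F(v,I)\le s\}$. We fix a well-ordering of $V$, used only to break ties.

\paragraph{Small Sets.}
Fix a length $W\ge h\delta$, and let
\[ m\eqdef\binom h2,\qquad \rho\eqdef 50W. \]
A set is \emph{small} if it is covered by $m$ balls of radius $\rho$ in $G$. Subsets of small sets are small. A set that is not small contains $m$ vertices at pairwise distances greater than $\rho$, as one sees by picking them greedily.

\paragraph{Exponential Radii.}
Let $\lambda\eqdef2\ln(2m)/\rho$, and let $\mathcal R$ be the distribution on $[\rho,2\rho]$ with density proportional to $e^{-\lambda y}$. Put $\tau\eqdef e^{-\lambda\rho}/(1-e^{-\lambda\rho})=1/(4m^2-1)$. For $R\sim\mathcal R$, the function $\phi(y)\eqdef\Pr[R\ge y]+\tau$ is proportional to $e^{-\lambda y}$ on $[\rho,2\rho]$ and is constant on either side of this interval. Thus $\phi(y+\eta)\ge e^{-\lambda\eta}\phi(y)$ for all real $y$ and $\eta\ge0$, which gives
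\begin{equation}\label{eq:texp}
\Pr[y\le R<y+\eta]\le(1-e^{-\lambda\eta})\bigl(\Pr[R\ge y]+\tau\bigr).
\end{equation}

\section{Decomposing Fat-Minor-Free Graphs}

This section proves Theorems~\ref{th:dec} and~\ref{th:dim}. Assume from now on that $G$ has no $\delta$-fat $K_h$ minor. The construction has two phases. The first runs for $h$ rounds and maintains a partition of $V$ into connected \emph{pieces}. Every piece $Z$ that is not small carries a domain $D\supseteq Z$, and is split by Algorithm~\ref{alg:split}. We will show that all pieces are small after $h$ rounds. The second phase carves each of them into $m$ clusters. Algorithm~\ref{alg:main} puts the two phases together. For infinite graphs we use only the first phase, read as a definition.

\begin{algorithm}[ht]
\caption{Split$(Z,D,r)$}\label{alg:split}
\begin{algorithmic}[1]
\REQUIRE A connected set $Z$, a domain $D\supseteq Z$, and a radius $r\in[11W,12W]$.
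\ENSURE A partition of $Z$ into pieces, some with a center and a domain.
\STATE let $F\leftarrow G[D]$, and let $I_0$ consist of the first vertex of $Z$.
\FOR{$k=0,1,2,\dots$}
\STATE let $I_{k+1}$ be the union of those components of $Z\cap B_F(I_k,12W)$ that intersect $I_k$ or are not small.
\STATE let $f_k(v)\leftarrow d_F(v,I_k)$ for all $v\in D$.
\STATE let $A_k\leftarrow I_{k+1}\cap B_F(I_k,r)$.
\ENDFOR
\STATE output the components of $A_0$.
\FOR{$k=1,2,\dots$}
\STATE output the components of $\{v\in A_k\setminus A_{k-1}: f_{k-1}(v)\le r\}$.\label{l:small}
\FORALL{$a\in\{r,r+W,r+2W,\dots\}$}
\STATE output the components of $\{v\in A_k\setminus A_{k-1}: a<f_{k-1}(v)\le a+W\}$, giving each the center $I_{k-1}$ and the domain $\{v\in D: B_G(v,\delta)\subseteq D,\ f_{k-1}(v)>7W\}$.\label{l:ann}
\ENDFOR
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{Decomposing Fat-Minor-Free Graphs}\label{alg:main}
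\begin{algorithmic}[1]
\REQUIRE A finite graph $G$ with no $\delta$-fat $K_h$ minor, and a scale $\Delta\ge200h\delta$.
\ENSURE A partition $\Pi$ of $V$.
\STATE let $W\leftarrow\Delta/200$, and start with the single piece $V$, whose domain is $V$.
\FOR{$j=1$ to $h$}
\STATE choose $r_j\in[11W,12W]$ uniformly and independently at random.
\STATE replace every piece $Z$ that is not small by the output of Split$(Z,D,r_j)$, where $D$ is the domain of $Z$.
\ENDFOR
\FORALL{pieces $Z$}
\STATE let $c_1,\dots,c_m\in V$ be such that $Z\subseteq\bigcup_i B_G(c_i,\rho)$.
\STATE choose $R_1,\dots,R_m\sim\mathcal R$ independently at random.
\STATE add to $\Pi$ the nonempty sets among $\bigl(Z\cap B_G(c_i,R_i)\bigr)\setminus\bigcup_{l<i}B_G(c_l,R_l)$, $i\in[m]$.
\ENDFOR
\RETURN $\Pi$.
\end{algorithmic}
\end{algorithm}

We first check that Split partitions $Z$. The sets $I_k$ do not depend on $r$, and
\[ I_k\subseteq A_k\subseteq I_{k+1}\subseteq Z\qquad\text{for all }k\ge0. \]
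Every neighbor of $I_k$ in $Z$ belongs to $I_{k+1}$. As $Z$ is connected, the sets $A_k$ increase to $Z$, and the output is a partition. The next lemma describes its parts.

\begin{lemma}\label{l:piece}
If a piece $Z'$ output by Split is not small, then it has a center $C\subseteq Z$, and there is $a\ge11W$ such that
\[ a<d_F(v,C)\le\min\{a+W,\,24W\}\qquad\text{for all }v\in Z'. \]
\end{lemma}

\begin{proof}
The set $A_0$ lies in a ball of radius $12W$, so it is small. A piece output in line~\ref{l:small} is a connected subset of $Z\cap B_F(I_{k-1},r)$ that avoids $A_{k-1}$, and therefore avoids $I_k$. It thus lies in a component of $Z\cap B_F(I_{k-1},12W)$ that was not put in $I_k$, and such a component is small.

Hence $Z'$ is output in line~\ref{l:ann}, with $C=I_{k-1}$ and $a\ge r\ge11W$. The bound $24W$ holds because $A_k\subseteq B_F(I_k,12W)$ and $I_k\subseteq B_F(I_{k-1},12W)$.
\end{proof}

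The centers are in general disconnected. They can, however, be reconnected while avoiding any $m$ given vertices.

\begin{lemma}\label{l:link}
Consider a call to Split, and let $X\subseteq V$ have $|X|=m$. For every $k$ there is a connected set $B$ such that $I_k\subseteq B\subseteq B_F(I_k,6W)$, and every vertex of $B\setminus I_k$ satisfies $d_G(\cdot,X)>38W$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ take $B=I_0$. Suppose $B$ works for $I_k$, and let $K$ be one of the components that make up $I_{k+1}$. If $K$ intersects $I_k$, then $B\cup K$ is connected.

Otherwise $K$ is not small, so some $u\in K$ has $d_G(u,X)>50W$. Let $L_K$ be a shortest path in $F$ from $u$ to $I_k$. Its length is at most $12W$, so all its vertices are at distance greater than $38W$ from $X$. Both its ends are in $I_{k+1}$, so it lies in $B_F(I_{k+1},6W)$. The union of $B$, $I_{k+1}$ and all the paths $L_K$ works for $I_{k+1}$.
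\end{proof}

We turn to the diameter requirement. The next two lemmas hold for every choice of $r_1,\dots,r_h\in[11W,12W]$, and also for infinite $G$. Consider a piece $Z_j$ that is not small after round $j$, and let
\[ V=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_j \]
be the pieces that contained it after each round. None of them is small. For $i\ge1$, let $C_i\subseteq Z_{i-1}$, $D_i$ and $a_i$ be the center, the domain and the number $a$ of $Z_i$. Put $D_0=V$, and let $F_i\eqdef G[D_{i-1}]$ be the subgraph in which $Z_{i-1}$ was split. Note that $D_0\supseteq D_1\supseteq\dots\supseteq D_j$.

\begin{lemma}\label{l:dom}
For every $1\le i\le j$,
\begin{enumerate}
\item[(i)] $B_G\bigl(Z_i,\,3W+(h-i)\delta\bigr)\subseteq D_i$;
\item[(ii)] $d_G\bigl(D_i,\,B_{F_i}(C_i,6W)\bigr)\ge\delta$.
\end{enumerate}
\end{lemma}

Part (i) shows in particular that $Z_i\subseteq D_i$, so every call to Split receives a valid input.

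\begin{proof}
We prove (i) by induction, noting that it is trivial for $i=0$. Let $\kappa=3W+(h-i)\delta\le4W$, and let $z\in Z_i$ and $v\in B_G(z,\kappa)$. By the induction hypothesis, $B_G(z,\kappa+\delta)\subseteq D_{i-1}$. It follows that $B_G(v,\delta)\subseteq D_{i-1}$, and that a shortest path in $G$ from $z$ to $v$ lies in $F_i$. By Lemma~\ref{l:piece}, $d_{F_i}(v,C_i)>11W-4W=7W$. Hence $v\in D_i$.

For (ii), suppose that $v\in D_i$ and $y\in B_{F_i}(C_i,6W)$ have $d_G(v,y)<\delta$. A shortest path between them lies in $B_G(v,\delta)\subseteq D_{i-1}$. Thus $d_{F_i}(v,C_i)<\delta+6W\le7W$, which contradicts $v\in D_i$.
\end{proof}

\begin{lemma}\label{l:minor}
After $h$ rounds, every piece is small.
\end{lemma}

\begin{proof}
Suppose that a piece $Z_h$ is not small, and use the notation above with $j=h$. We construct a $\delta$-fat $K_h$ minor.

Choose vertices $x_e\in Z_h$, one for each of the $m$ pairs $e\subseteq[h]$, at pairwise distances greater than $50W$. Let $X$ be the set of these vertices. For $i\in[h]$, apply Lemma~\ref{l:link} to $X$ and to the center $C_i$. This gives a connected set $B_i$ with
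\begin{equation}\label{eq:branch}
C_i\subseteq B_i\subseteq B_{F_i}(C_i,6W)\subseteq D_{i-1},\qquad d_G(B_i\setminus C_i,X)>38W.
\end{equation}
For $i\in e$, let $Q_{e,i}$ be a shortest path in $F_i$ from $x_e$ to $C_i$. It lies in $D_{i-1}$, and by Lemma~\ref{l:piece} its length is at most $24W$. For $e=\{i,j\}$, the union $Q_{e,i}\cup Q_{e,j}$ is connected and meets both $B_i$ and $B_j$. Let $P_e$ be a shortest path from $B_i$ to $B_j$ inside this union. Its interior avoids $B_i\cup B_j$. It remains to verify three kinds of distances.

\emph{Two branch sets.} If $i<l$, then $B_l\subseteq D_{l-1}\subseteq D_i$. By \eqref{eq:branch} and Lemma~\ref{l:dom}(ii), $d_G(B_i,B_l)\ge\delta$.

\emph{Two paths.} Each $P_e$ lies in $B_G(x_e,24W)$. So for $e\ne e'$ we have $d_G(P_e,P_{e'})>50W-48W\ge\delta$.

\emph{A path and a branch set.} It suffices to show that $d_G(Q_{e,i},B_l)\ge\delta$ whenever $i\in e$ and $l\ne i$. If $l<i$, then $Q_{e,i}\subseteq D_{i-1}\subseteq D_l$, and Lemma~\ref{l:dom}(ii) applies again. So let $l>i$. By \eqref{eq:branch}, the set $B_l\setminus C_l$ is at distance greater than $38W-24W\ge\delta$ from $Q_{e,i}$.

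The only remaining possibility is that $d_G(y,u)<\delta$ for some $y\in Q_{e,i}$ and $u\in C_l$. We have $u\in Z_{l-1}\subseteq Z_i$. By Lemma~\ref{l:dom}(i), $B_G(u,\delta)\subseteq D_i\subseteq D_{i-1}$, and therefore $d_{F_i}(y,u)<\delta$. Lemma~\ref{l:piece}, applied to $u,x_e\in Z_i$, gives
\[ d_{F_i}(y,C_i)>a_i-\delta\qquad\text{and}\qquad d_{F_i}(x_e,C_i)\le a_i+W. \]
Since $y$ lies on a shortest path in $F_i$ from $x_e$ to $C_i$, we get $d_{F_i}(x_e,y)<W+\delta$. Consequently $d_G(x_e,u)<W+2\delta\le3W$. But $x_e\in Z_l$, so Lemma~\ref{l:dom}(i) puts $u$ in $D_l$. This is impossible, because $u\in C_l$ and $d_G(D_l,C_l)\ge\delta$ by Lemma~\ref{l:dom}(ii).

Thus the sets $B_i$ and the paths $P_e$ form a $\delta$-fat $K_h$ minor, a contradiction.
\end{proof}

By Lemma~\ref{l:minor}, the vertices $c_1,\dots,c_m$ in Algorithm~\ref{alg:main} exist. Since $\rho\le R_i\le2\rho$, the second phase partitions every piece into clusters of diameter at most $4\rho=\Delta$. This establishes Definition~\ref{def:beta}(a).

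We now prove the padding property. Although Split carves unboundedly many balls, only two centers threaten a given small ball.

\begin{lemma}\label{l:threat}
Consider a call Split$(Z,D,r)$, and a ball $Q=B_G(x,s)\subseteq Z$ with $s\le W/8$. There are at most two intervals, each of length at most $2s$ and independent of $r$, such that $Q$ lies in a single output piece whenever $r+W\mathbb Z$ avoids these intervals.
\end{lemma}

\begin{proof}
The set $Q$ is connected, and any two of its vertices are at distance at most $2s$ in $F$. Let $k\ge0$ be the least index for which $Q$ meets $I_{k+1}$. It does not depend on $r$. Take the intervals
\[ \bigl[\min_Q f_k,\ \max_Q f_k\bigr)\qquad\text{and, if $k\ge1$,}\qquad\bigl[\min_Q f_{k-1},\ \max_Q f_{k-1}\bigr), \]
and assume that $r+W\mathbb Z$ avoids them.

If $k\ge1$, then $Q$ avoids $I_k$ and hence $A_{k-1}$. Next, $f_{k+1}\le2s\le r$ on $Q$. So $Q$ is a connected subset of $Z\cap B_F(I_{k+1},12W)$ that meets $I_{k+1}$. It follows that $Q\subseteq I_{k+2}$, and thus $Q\subseteq A_{k+1}$.

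Suppose that $Q$ meets $A_k$. Then $\min_Q f_k\le r$, and our assumption gives $\max_Q f_k\le r$. So $Q$ lies in one component of $Z\cap B_F(I_k,12W)$. This component meets $I_{k+1}$, and is therefore contained in it. Hence $Q\subseteq A_k$.

We conclude that one of the following holds: $Q\subseteq A_0$; or $k\ge1$ and $Q\subseteq A_k\setminus A_{k-1}$; or $Q\subseteq A_{k+1}\setminus A_k$. In the second case Split divides the layer further using thresholds from $r+W\mathbb Z$ for $f_{k-1}$, and in the third case it does so for $f_k$. By assumption, no such threshold separates two vertices of $Q$. Finally, taking components does not split the connected set $Q$.
\end{proof}

To complete the proof of Theorem~\ref{th:dec}, fix $x\in V$ and $0\le\gamma\le1/2000$. Let $s=\gamma\Delta=200\gamma W\le W/8$ and $Q=B_G(x,s)$. Condition on any outcome of the first $j-1$ rounds that leaves $Q$ inside one piece. The radius $r_j$ is uniform modulo $W$. By Lemma~\ref{l:threat}, $Q$ also survives round $j$ with probability at least
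\[ 1-4s/W\ge2^{-8s/W}, \]
where we used $1-y\ge4^{-y}$ for $0\le y\le1/2$. So $Q$ survives the first phase with probability at least $2^{-8hs/W}=2^{-1600h\gamma}$.

For the second phase we use the calculation of \cite{Bartal96,KK17}. Condition on the first phase, and suppose that $Q$ lies in a piece $Z$. Let $y_i=d_G(c_i,Q)$, and let $\mathcal E_i$ be the event that $R_l<y_l$ for all $l<i$, i.e., that no earlier ball meets $Q$. The ball $B_G(c_i,R_i)$ contains $Q$ whenever $R_i\ge y_i+2s$. So if $Q$ is split, then for some $i$ both $\mathcal E_i$ and $y_i\le R_i<y_i+2s$ hold. Put $q=e^{-2\lambda s}=(2m)^{-4s/\rho}$. By independence and \eqref{eq:texp},
\[ \Pr[Q\text{ is split}]\le(1-q)\sum_{i\in[m]}\Pr[\mathcal E_i]\bigl(\Pr[R_i\ge y_i]+\tau\bigr)\le(1-q)(1+m\tau). \]
The last step holds because the events $\mathcal E_i\cap\{R_i\ge y_i\}$ are disjoint. Since $s\le\rho/4$, we have $m\tau\le1/(2m)\le q$, and the right-hand side is at most $1-q^2$. Thus $Q$ survives the second phase with probability at least
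\[ q^2=(2m)^{-32\gamma}\ge2^{-64h\gamma}, \]
using $2m\le h^2\le2^{2h}$. Altogether, $\Pr[Q\subseteq\Pi(x)]\ge2^{-1664h\gamma}\ge2^{-2000h\gamma}$, which proves Theorem~\ref{th:dec}. \qed

\medskip
It remains to prove Theorem~\ref{th:dim}. We allow $G$ to be infinite. For $s<1$ the family of singletons suffices, so let $s\ge1$ and set $W=\max\{8s,h\delta\}\le8h\delta s$. For every $\sigma\in\{0,1,2\}^h$, run the first phase with the radii
\[ r_j=11W+\sigma_jW/3, \]
and let $\Pi_\sigma$ be the resulting partition. Define
\[ \mathcal U_\sigma\eqdef\bigl\{\{x\in V:B_G(x,s)\subseteq S\}\;:\;S\in\Pi_\sigma\bigr\}. \]
Each of these $3^h$ families is $s$-separated. Indeed, if $B_G(x,s)\subseteq S$, then no vertex within distance $s$ of $x$ belongs to another piece.

By Lemma~\ref{l:minor}, every $S\in\Pi_\sigma$ is connected and is covered by $m$ balls of radius $\rho$. Call two of these balls adjacent if they contain equal or adjacent vertices of $S$. The balls that meet $S$ then form a connected graph, so the diameter of $S$ is at most
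\[ m(2\rho+1)\le51h^2W\le500h^3\delta s. \]

Finally, the families cover $V$. Given $x$, we choose $\sigma_1,\dots,\sigma_h$ in turn so that $B_G(x,s)$ is never split. If its current piece is small, any value of $\sigma_j$ will do. Otherwise, each of the two intervals in Lemma~\ref{l:threat} has length at most $2s<W/3$, and so rules out at most one of the three values. At least one value remains. For the resulting $\sigma$, the vertex $x$ lies in a member of $\mathcal U_\sigma$. This proves Theorem~\ref{th:dim}. \qed

\begin{thebibliography}{AGGNT14}

\bibitem[AD25]{AD25} S.~Albrechtsen and J.~Davies. Counterexample to the conjectured coarse grid theorem. arXiv preprint, 2025.

\bibitem[AGGNT14]{AGGNT14} I.~Abraham, C.~Gavoille, A.~Gupta, O.~Neiman, and K.~Talwar. Cops, robbers, and threatening skeletons: padded decomposition for minor-free graphs. In \emph{STOC}, 2014; \emph{SIAM J. Comput.}, 48(3):1120--1145, 2019.

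\bibitem[Bar96]{Bartal96} Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. In \emph{FOCS}, 1996.

\bibitem[BBE+24]{BBE24} M.~Bonamy, N.~Bousquet, L.~Esperet, C.~Groenland, C.-H.~Liu, F.~Pirot, and A.~Scott. Asymptotic dimension of minor-closed families and Assouad--Nagata dimension of surfaces. \emph{J. Eur. Math. Soc.}, 26, 2024.

\bibitem[BLPP26]{BLPP26} \'E.~Bonnet, H.~Le, M.~Pilipczuk, and M.~Pilipczuk. Coarse balanced separators in fat-minor-free graphs. arXiv:2604.11318, 2026.

\bibitem[CCTZ25]{CCTZ25} H.-C.~Chang, J.~Conroy, Z.~Tan, and D.~W.~Zheng. $O(1)$-distortion planar emulators for string graphs. arXiv preprint, 2025.

\bibitem[CF25]{CF25} J.~Conroy and A.~Filtser. How to protect yourself from threatening skeletons: optimal padded decompositions for minor-free graphs. In \emph{STOC}, 2025.

\bibitem[Dav25]{Davies25} J.~Davies. String graphs are quasi-isometric to planar graphs. arXiv preprint, 2025.

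\bibitem[DHIM24]{DHIM24} J.~Davies, R.~Hickingbotham, F.~Illingworth, and R.~McCarty. Fat minors cannot be thinned (by quasi-isometries). arXiv preprint, 2024.

\bibitem[Dis23]{Distel23} M.~Distel. Proper minor-closed classes of graphs have Assouad--Nagata dimension 2. arXiv preprint, 2023.

\bibitem[FKLL26]{FKLL26} A.~Filtser, N.~Karol, H.~Le, and F.~Lehner. Induced-minor-free graphs admit a star-based separator of size $\tilde O(\sqrt n)$. arXiv:2611.11513, 2026.

\bibitem[FT03]{FT03} J.~Fakcharoenphol and K.~Talwar. An improved decomposition theorem for graphs excluding a fixed minor. In \emph{RANDOM-APPROX}, 2003.

\bibitem[GP25]{GP25} A.~Georgakopoulos and P.~Papasoglu. Graph minors and metric spaces. \emph{Combinatorica}, 45, 2025.

\bibitem[Gro93]{Gromov93} M.~Gromov. Asymptotic invariants of infinite groups. In \emph{Geometric Group Theory, Vol.~2}. Cambridge University Press, 1993.

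\bibitem[Hic25]{Hick25} R.~Hickingbotham. Induced minors, asymptotic dimension, and Baker's technique. arXiv preprint, 2025.

\bibitem[KK17]{KK17} L.~Kamma and R.~Krauthgamer. Metric decompositions of path-separable graphs. \emph{Algorithmica}, 79, 2017. arXiv:1504.07019.

\bibitem[KLMN05]{KLMN05} R.~Krauthgamer, J.~R.~Lee, M.~Mendel, and A.~Naor. Measured descent: a new embedding method for finite metrics. \emph{Geom. Funct. Anal.}, 15, 2005.

\bibitem[KPR93]{KPR93} P.~Klein, S.~A.~Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. In \emph{STOC}, 1993.

\bibitem[Lee17]{Lee17} J.~R.~Lee. Separators in region intersection graphs. In \emph{ITCS}, 2017.

\bibitem[Liu25]{Liu25} C.-H.~Liu. Assouad--Nagata dimension of minor-closed metrics. \emph{Proc. London Math. Soc.}, 2025.

\bibitem[OR15]{OR15} M.~I.~Ostrovskii and D.~Rosenthal. Metric dimensions of minor excluded graphs and minor exclusion in groups. \emph{Internat. J. Algebra Comput.}, 25, 2015.

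\end{thebibliography}

\end{document}
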